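\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newenvironment{parts}{\begin{list}{}{\setlength{\itemindent}{0pt}
 \setlength{\labelwidth}{1.5\parindent}\setlength{\labelsep}{.5\parindent}
 \setlength{\leftmargin}{2\parindent}\setlength{\itemsep}{0pt}}}{\end{list}}
\newcommand{\Part}[1]{\item[\upshape#1]}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ecal}{\mathcal{E}}
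\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\Kbar}{\bar K}
\newcommand{\bfmu}{\boldsymbol{\mu}}
\newcommand{\bfe}{\boldsymbol{e}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\prim}{\textup{prim}}
\newcommand{\ab}{\textup{ab}}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title[Open Image for Periodic Points]{An Open Image Theorem for Periodic Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The absolute Galois group of a number field $K$ acts on the points of exact
period $n$ of a rational map $f\in K(z)$ through a wreath product $W_n$. We
prove an analogue of Serre's open image theorem for every $f$ in an explicit
congruence class, in infinitely many degrees. One such map is
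$z^4(z-1)^8/2$ over $\QQ$. For these maps and all sufficiently large $n$, the
$n$th dynatomic polynomial is irreducible and its Galois group contains the
commutator subgroup of $W_n$. Over $K^{\ab}$, the representation on all
periodic points has open image in the commutator subgroup of $\prod W_n$. We
give applications to portrait moduli spaces and to counting periodic points
in number fields.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our aim is to determine, up to an abelian quotient, the Galois groups of the
periodic points of a fixed rational map as the period goes to infinity. Let
$K$ be a number field, let $\Gamma_K=\Gal(\Kbar/K)$, and let $f\in K(z)$ have
degree $d\ge2$. The set $X_n\subset\PP^1(\Kbar)$ of points of exact period $n$
is a union of $r_n$ cycles, and the permutations of $X_n$ that commute with
$f$ form a wreath product
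\[
  W_n\cong(\ZZ/n\ZZ)^{r_n}\rtimes\Scal_{r_n}.
\]
The action of Galois gives the \emph{dynatomic representations}
\[
  \rho_n:\Gamma_K\longrightarrow W_n
  \quad\text{and}\quad
  \rho=(\rho_n):\Gamma_K\longrightarrow\prod_{n\ge1}W_n .
\]
They play the role of the representations on the torsion points of an elliptic
curve, whose images are large by Serre's theorem~\cite{Serre}. Finding the size
of the image of $\rho_n$ is one of the basic open problems listed
in~\cite[Section~6]{Trends}.

The problem has a natural reading in terms of the portrait moduli spaces
$\Mcal_d^1[\Pcal]$ of Doyle and Silverman~\cite{DS}. As $\Pcal$ runs over unions
of cycles, these spaces form a tower over $\Mcal_d^1$, and one asks whether the
tower stays irreducible above a given rational point. Hilbert's irreducibility
theorem applies to finitely many levels at a time, and says nothing about a
fixed $f$ when $n\to\infty$. We know of no map over a number field for which it
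had been proved even that $\Gamma_K$ is transitive on $X_n$ for all large $n$.
We treat all maps of the following kind.

\begin{definition}\label{def:wild}
Let $\gp$ be a prime of $K$ above $p$, with local ring $\Ocal_\gp\subset K$ and
uniformizer $\pi$. Let $s\ge2$, and let $q_1<q_2<\dots<q_s$ be powers of $p$
such that
\[
  d:=q_1+\dots+q_s<q_1^2 .
\]
A map $f\in K(z)$ is \emph{wild at $\gp$} if $f=F_0/F_1$ for polynomials
$F_0,F_1\in\Ocal_\gp[z]$ of degree at most $d$ satisfying
\[
  F_0\equiv\prod_{i=1}^s(z-a_i)^{q_i}
  \quad\text{and}\quad
  F_1\equiv\pi \pmod{\pi^2},
\]
where $a_1,\dots,a_s\in\Ocal_\gp$ are distinct modulo $\gp$.
\end{definition}

Such a map has degree exactly $d$; see Section~\ref{sec:local}. We write $W_n'$
for the commutator subgroup of $W_n$.

\begin{theorem}\label{thm:main}
Let $f\in K(z)$ be wild at some prime of $K$. There is an integer
$n_0=n_0(f,K)$ with the following properties.
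\begin{parts}
\Part{(a)} For every $n\ge n_0$, the $n$th dynatomic polynomial of $f$ is
irreducible over $K$.
\Part{(b)} For every $n\ge n_0$, the image of $\rho_n$ contains $W_n'$. Thus its
index in $W_n$ divides $2n$.
\Part{(c)} The image of $\rho$ contains $\prod_{n\ge n_0}W_n'$. Thus
$\rho\bigl(\Gal(\Kbar/K^{\ab})\bigr)$ is an open subgroup of
$\prod_{n\ge1}W_n'$.
\end{parts}
\end{theorem}

\begin{example}
The theorem applies over $\QQ$ to the map
\[
  f(z)=\frac{z^4(z-1)^8+4R_0(z)}{2+4R_1(z)}
\]
for all $R_0,R_1\in\ZZ[z]$ of degree at most $12$. More generally, taking $s=2$
gives wild maps over every number field in each degree $d=p^a+p^b$ with
$a<b<2a$, that is, in degrees
\[
  12,\ 24,\ 36,\ 40,\ 48,\ 80,\ 96,\ 108,\ 144,\ 150,\ \dots.
\]
Being wild is a congruence condition. So in each of these degrees the wild maps
are Zariski dense in $\Mcal_d^1$, and they make up a positive proportion of the
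maps over $\QQ$ ordered by height. If the residue field at a prime above $2$ is
large enough, then one obtains any degree $d$ that is not a power of $2$ and
whose $2$-part exceeds $\sqrt d$.
\end{example}

\begin{remark}
Theorem~\ref{thm:main} falls short of a full solution in two ways. The degrees
it covers have density zero and do not include $d=2$. And it does not determine
the image of $\rho_n$ in the abelian group $W_n/W_n'$, so it bounds the index by
$2n$ and not by a constant. For comparison, $\#W_n=n^{r_n}r_n!$ with
$r_n\sim d^n/n$.
\end{remark}

We give two applications for wild maps. First, the fibers of the portrait
moduli spaces over $f$ are irreducible for unions of long cycles
(Corollary~\ref{cor:portraits}). Second, a finite extension $L/K$ contains at
most $(1+o(1))\log_d[L:K]$ periodic points of $f$, and this is sharp
(Corollary~\ref{cor:count}).

Here is the idea of the proof. At $\gp$, the points of period $n$ fall into
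clusters, each having at least $q_1^n$ points, and inertia is transitive on
nearly every cluster. So a Galois orbit is essentially a union of clusters. The
product formula forces the orbit to be equidistributed among $\gp$-adic discs,
with an error of about the square root of its size. Since $q_1^2>d$, this error
is less than one cluster. Hence most small discs contain \emph{exactly} the
expected number of points of the orbit. Reducing this equality modulo $p$ tells
us whether the smallest cluster in the disc belongs to the orbit, and the answer
does not depend on the disc. It follows that the orbit is almost everything or
almost nothing, and a further argument rules out the second case.

The paper is organized as follows. Section~\ref{sec:earlier} discusses related
work, and Section~\ref{sec:background} states the results that we quote.
Section~\ref{sec:local} constructs the clusters, and Section~\ref{sec:inertia}
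computes the action of inertia on them. The equidistribution estimate is in
Section~\ref{sec:discrepancy}. Parts (a), (b) and (c) of Theorem~\ref{thm:main}
are proved in Sections~\ref{sec:irred}, \ref{sec:image} and~\ref{sec:adelic},
the last of which also contains the applications. Section~\ref{sec:questions}
poses two questions.

\section{Earlier Results}\label{sec:earlier}

The Galois theory of periodic points goes back to
Vivaldi--Hatjispyros~\cite{VH} and Morton--Patel~\cite{MP}. The later work
closest to ours is of three kinds.
\begin{itemize}
\item \emph{Generic maps.} For $z^d+c$ with $c$ transcendental, the image of
$\rho_n$ is the full wreath product: Bousch~\cite{Bousch},
Lau--Schleicher~\cite{LS}, Morton~\cite{Morton}.
\item \emph{Fixed period.} For a given $n$, the same then holds for
$c\in\QQ$ outside a thin set depending on $n$. Krumm~\cite{Krumm} shows that this
set is finite for $d=2$ and several small $n$.
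\item \emph{Fixed map.} Baker~\cite{Baker} proves for every $f$ that
$[K(X_n):K]\gg\#X_n/\log\#X_n$. This is of the right order of magnitude, up to
the logarithm, for $f(z)=z^2$, where the image of $\rho_n$ is abelian.
\end{itemize}
Doyle~\cite{Doyle} asks the finite index question for the full set of
preperiodic points of a quadratic polynomial, and notes the lack of examples
over $\QQ$. For the tree of iterated preimages of a point, examples with maximal
Galois group are known; see~\cite[Section~5]{Trends}. They are found by climbing
a tower of fields one step at a time. The fields $K(X_n)$ do not form such a
tower.

Several of our tools are borrowed. Equidistribution by way of the product
formula and an energy estimate is due to Baker--Rumely~\cite{BR} and
Favre--Rivera-Letelier~\cite{FRL1}. The sharp estimate that we use is
Baker's~\cite{Baker}, which builds on Benedetto's~\cite{Benedetto}. Maps that
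act inseparably on a Cantor set of $p$-adic discs, such as $(z^p-z^{p^2})/p$,
occur in the work of Rivera-Letelier and Favre~\cite{FRL2,RL}. The use of tame
characters of high level to make inertia act irreducibly is modeled
on~\cite[\S1]{Serre}. The new ingredients are a family of maps for which inertia
is primitive on every aperiodic cluster, and the congruence argument of
Proposition~\ref{prop:dichotomy}, which turns equidistribution into
irreducibility.

\section{Notation and Background}\label{sec:background}

We write $\Scal_r$ and $\Acal_r$ for the symmetric and alternating groups,
$G_n\subseteq W_n$ for the image of $\rho_n$, and $V_n\subset(\ZZ/n\ZZ)^{r_n}$
for the subgroup of vectors with coordinate sum zero. The standard basis
vectors are denoted by $\bfe_i$.

\begin{lemma}\label{lem:wreath}
Suppose that $r=r_n\ge5$.
\begin{parts}
\Part{(a)} The group $W_n'$ equals $V_n\rtimes\Acal_r$ and has index $2n$. It is
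perfect, and each of its non-trivial quotients surjects onto $\Acal_r$.
\Part{(b)} For $m\le r-2$, the group $W_n'$ is transitive on the $m$-tuples of
points of $X_n$ that lie in distinct cycles.
\end{parts}
\end{lemma}
\begin{proof}
(a) The subgroup $V_n\rtimes\Acal_r$ is normal with quotient
$\ZZ/n\ZZ\times\ZZ/2\ZZ$. It is perfect, because $\Acal_r$ is perfect and
$\bfe_i-\bfe_j=\sigma(\bfe_j-\bfe_k)-(\bfe_j-\bfe_k)$ whenever $\sigma(j)=i$ and
$\sigma(k)=k$. So any simple quotient is non-abelian, kills $V_n$, and equals
$\Acal_r$.

(b) The group $\Acal_r$ is $(r-2)$-transitive, and $V_n$ rotates any $r-1$ cycles
independently.
\end{proof}

Next let $F$ be a homogeneous lift of $f$ to $K^2$. For each place $\nu$ of $K$,
extend $|\cdot|_\nu$ to $\Kbar$. For distinct $x,y\in\Kbar$, put
\begin{align*}
  H_\nu(x)&:=\lim_{m\to\infty}d^{-m}\log\|F^m(x,1)\|_\nu,\\
  g_\nu(x,y)&:=-\log|x-y|_\nu+H_\nu(x)+H_\nu(y)-\frac{\log|\Res F|_\nu}{d(d-1)}.
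\end{align*}

\begin{theorem}[Baker {\cite[Theorem~1.1 and \S3]{Baker}}]\label{thm:baker}
\leavevmode
\begin{parts}
\Part{(a)} There are constants $C_\nu\ge0$, almost all zero, such that every
finite non-empty set $B\subset\Kbar$ satisfies
\[
  \sum_{x\ne y\in B}g_\nu(x,y)\ge-C_\nu\,\#B\log\#B .
\]
\Part{(b)} If $S$ is a finite $\Gamma_K$-stable set of pairs of distinct
periodic points in $\Kbar$, then
\[
  \sum_\nu[K_\nu:\QQ_\nu]\sum_{(x,y)\in S}g_\nu(x,y)=0 .
\]
\end{parts}
\end{theorem}

Part (b) is the product formula, together with the vanishing of the canonical
height at periodic points. We also need three classical facts.

\begin{theorem}\label{thm:classical}
\leavevmode
\begin{parts}
\Part{(a)} \textup{(Zsigmondy \cite{Zsigmondy})} For a prime $p$ and an integer
$N\ge7$, there is a prime $\ell$ modulo which $p$ has order $N$.
\Part{(b)} \textup{(Marggraf; see \cite[Theorem~13.5]{Wielandt})} Suppose that a
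primitive subgroup of $\Scal_r$ has a subgroup that is transitive on $m$ points
and fixes the others, where $1<m<r/2$. Then it contains $\Acal_r$.
\Part{(c)} \textup{(Schur \cite{Schur})} For $r\ge9$, the Schur multipliers of
$\Acal_{r-1}$ and $\Acal_r$ have order $2$, and the double cover of $\Acal_r$
restricts to that of $\Acal_{r-1}$. Hence a central extension of $\Acal_r$ that
splits over $\Acal_{r-1}$ is split.
\end{parts}
\end{theorem}

\section{The $\gp$-adic Dynamics of a Wild Map}\label{sec:local}

\begin{center}
\framebox{\parbox{.85\hsize}{From now on $f$ is wild at $\gp$. Constants, and the
meaning of ``large $n$,'' depend only on $f$ and $K$ unless we say otherwise.}}
\end{center}

Fix an embedding $\Kbar\subset\Kbar_\gp$, and let $v$ be the valuation on
$\Kbar_\gp$ with $v(\pi)=1$. Set
\[
  q:=q_1,\qquad q_i=p^{b_i},\qquad \tau:=\frac1{q-1}.
\]
Since $q<q_2\le q_s\le d-q<q(q-1)$, we have
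\begin{equation}\label{eq:sizes}
  2\le b_1<\dots<b_s<2b_1
  \quad\text{and}\quad
  \tau<q/q_s<1 .
\end{equation}
Let $F$ be the pair obtained by homogenizing $F_0$ and $F_1$ to degree $d$. The
forms $F_0$ and $F_1/\pi$ have no common zero modulo $\gp$, so
\begin{equation}\label{eq:res}
  v(\Res F)=d .
\end{equation}
In particular $f$ has degree $d$.

A \emph{disc of depth $t\in\QQ$} is a set $\{z\in\Kbar_\gp:v(z-y)\ge t\}$. A
\emph{coordinate} on it is a function $Z=(z-y)/\xi$, where $y$ is any point of
the disc and $v(\xi)=t$. We write $\bar Z$ for its reduction, which takes values
in $\bar\FF_p$. A rational function without poles on a disc is a convergent power
series in $Z$, and the least valuation of its coefficients is the least
valuation of its values. So a rational function that maps one disc into another
has a \emph{reduction} in $\bar\FF_p[Z]$, once coordinates are chosen. By the
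Weierstrass preparation theorem, if a function has integral values and non-zero
reduction, then its zeros correspond under $\bar Z$, with multiplicities, to the
zeros of its reduction.

Let $D$ be the disc $v(z)\ge0$, and let $D_i$ be the disc of depth $1/q_i$ about
$a_i$. The $D_i$ lie in distinct residue classes of $D$.

\begin{lemma}\label{lem:form}
Let $1\le i\le s$.
\begin{parts}
\Part{(a)} If $v(z-a_i)\ge1$, then $v\bigl(f(z)\bigr)\ge1$.
\Part{(b)} There is a unit $\gamma_i$ such that for all $y,y+h\in D_i$,
\[
  v\bigl(f(y+h)-f(y)-\gamma_ih^{q_i}/\pi\bigr)>\tau .
\]
\Part{(c)} Let $E\subseteq D$ be a disc of depth $t\le\tau$. Then
$E'=D_i\cap f^{-1}(E)$ is a disc of depth $(1+t)/q_i\le\tau$. In any
coordinates, the reduction of $f:E'\to E$ has the form $\beta Z^{q_i}+\beta'$
with $\beta\ne0$.
\end{parts}
\end{lemma}
\begin{proof}
Let $P=\prod(z-a_j)^{q_j}$. We have $f=(P/\pi+\pi R_0)/(1+\pi R_1)$ with
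$R_0,R_1\in\Ocal_\gp[z]$. On $D_i$ we have $v(P)\ge1$, and therefore
$v(f-P/\pi)\ge1$. This gives (a).

(b) Let $z\in D_i$ and $j\ne i$. Then $(z-a_j)^{q_j}-(a_i-a_j)^{q_j}$ is
congruent to $(z-a_i)^{q_j}$ modulo $p$, so its valuation is at least
$\min\{1,q_j/q_i\}\ge q/q_s$. With $\gamma_i=\prod_{j\ne i}(a_i-a_j)^{q_j}$, it
follows from~\eqref{eq:sizes} that
\[
  v\bigl(f(z)-\gamma_i(z-a_i)^{q_i}/\pi\bigr)\ge q/q_s>\tau
  \quad\text{for $z\in D_i$.}
\]
Finally, $(y+h-a_i)^{q_i}-(y-a_i)^{q_i}-h^{q_i}$ is $p$ times an integral form
of degree $q_i$ in $y-a_i$ and $h$. Its valuation is thus at least $2$, and (b)
follows.

(c) By (a) and (b), the map $f$ sends $D_i$ into $D$ with a reduction of degree
$q_i$. Hence $f(D_i)=D$, and we may choose $y\in D_i$ with $f(y)\in E$. Since
$t\le\tau$, part (b) shows that a point $y+h\in D_i$ maps into $E$ if and only if
$q_iv(h)-1\ge t$. It also shows that the reduction is $\beta Z^{q_i}$ in
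coordinates centered at $y$ and $f(y)$. Other coordinates differ from these by
affine maps. Lastly, $(1+t)/q_i\le(1+\tau)/q=\tau$.
\end{proof}

We consider words in the letters $1,\dots,s$. For a word $u=i_1\cdots i_m$ of
length $|u|=m$, define
\begin{gather*}
  q_u:=q_{i_1}\cdots q_{i_m},\qquad
  \mu(u):=\frac{q_u}{d^m},\qquad
  t_u:=\sum_{j=1}^m\frac1{q_{i_1}\cdots q_{i_j}},\\
  D_u:=\bigl\{z:f^{j-1}(z)\in D_{i_j}\text{ for }1\le j\le m\bigr\}.
\end{gather*}
Then $\mu$ is a probability measure on the words of each given length. Since
$t_{iu}=(1+t_u)/q_i$, Lemma~\ref{lem:form}(c) shows that $D_u$ is a disc of depth
$t_u\le\tau$. Distinct words of the same length give disjoint discs. A word is
\emph{primitive} if it is not a power of a shorter word.

\begin{definition}
Let $w$ be a non-empty word. Its \emph{cluster} is
\[
  C_w:=\bigl\{x\in D_w:f^{|w|}(x)=x\bigr\}.
\]
We also put
\[
  E_w:=\bigcap_{j\ge1}D_{w^j}
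  \quad\text{and}\quad
  \lambda_w:=\lim_{j\to\infty}t_{w^j}=\frac{q_wt_w}{q_w-1}.
\]
\end{definition}

\begin{proposition}\label{prop:clusters}
\leavevmode
\begin{parts}
\Part{(a)} The set $E_w$ is a disc of depth $\lambda_w$. It has a coordinate
$Z_w$, centered at a point of $C_w$, such that $\bar Z_w$ maps $C_{w^j}$
bijectively onto $\FF_{q_w^j}$ for every $j\ge1$. In particular $\#C_w=q_w$.
\Part{(b)} The map $f^n$ has $d^n+1$ distinct fixed points. For $n\ge2$, the set
$X_n$ lies in the disjoint union of the $C_w$ with $|w|=n$.
\Part{(c)} The map $f$ sends $C_{iu}$ bijectively onto $C_{ui}$. If $w$ is
primitive, then $C_w\subseteq X_{|w|}$, and each cycle meets $C_w$ at most once.
\end{parts}
\end{proposition}
\begin{proof}
(a) Let $m=|w|$. By Lemma~\ref{lem:form}(c), the reduction of $f^m:D_w\to D$ has
degree $q_w$. The function $z$ has constant reduction on $D_w$. So $f^m(z)-z$ has
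a zero $x_0\in D_w$. The point $x_0$ lies in every $D_{w^j}$, so $E_w$ is the disc
of depth $\lambda_w$ about $x_0$. Likewise $E_w$ contains every $C_{w^j}$.

Now $E_w=D_w\cap f^{-m}(E_w)$. Applying Lemma~\ref{lem:form}(c) $m$ times, we see
that $f^m:E_w\to E_w$ has reduction $\beta Z^{q_w}$ in a coordinate centered at
$x_0$. After rescaling we may assume that $\beta=1$. The fixed points of $f^{mj}$
in $E_w$ then correspond to the roots of $Z^{q_w^j}-Z$, and they are simple.

(b) The clusters with $|w|=n$ contain $d^n$ simple fixed points of $f^n$. Taking
$n=1$, we find a further fixed point of $f$, lying in none of the $D_i$. This
accounts for all $d^n+1$ fixed points of $f^n$.

(c) The first assertion is clear. The rest holds because the rotations of a
primitive word are distinct.
\end{proof}

By (b), for $n\ge2$ the $n$th dynatomic polynomial has simple roots, and its set
of roots is $X_n$. Also
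\begin{equation}\label{eq:count}
  d^n-O(d^{n/2})\le\#X_n=nr_n\le d^n\quad\text{for $n\ge2$.}
\end{equation}

\section{The Action of Inertia}\label{sec:inertia}

Let $I\subset\Gamma_K$ be the inertia group of $v$, and let $e_w$ be the
denominator of $\lambda_w$. Since $q_wt_w$ is an integer, $e_w$ divides $q_w-1$.
We write $\bfmu_e$ for the group of $e$th roots of unity in $\bar\FF_p$.

\begin{lemma}\label{lem:denominator}
\leavevmode
\begin{parts}
\Part{(a)} If $w$ is primitive, then $\FF_p(\bfmu_{e_w})=\FF_{q_w}$.
\Part{(b)} For $Q\ge1$, at most $Q^2$ primitive words satisfy $e_w\le Q$.
\Part{(c)} If $w=1^{n-1}2$, then $(q_w-1)/e_w$ divides $q_2-q_1$.
\end{parts}
\end{lemma}
\begin{proof}
The base $p$ expansion of $\lambda_w\in(0,1)$ is obtained from the infinite word
$www\cdots$ by replacing each letter $i$ with $b_i-1$ zeros followed by a one.
The $b_i$ are distinct and at least $2$, so $www\cdots$ can be recovered from
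$\lambda_w$ by reading the gaps between the ones. Thus distinct primitive words
give distinct fractions, which proves (b). It also follows that for primitive
$w$, the least period of the expansion is $\log_pq_w$. That period is the order
of $p$ modulo $e_w$, which proves (a).

In (c) we have $\lambda_w=a/(q_w-1)$ with $a=q_2(q^{n-2}+\dots+q+1)+1$. Since
$(q-1)a=(q_w-1)-(q_2-q)$, the greatest common divisor of $a$ and $q_w-1$ divides
$q_2-q$.
\end{proof}

We shall use twice the following observation. If a subgroup
$H\subseteq\FF^\times$ generates the finite field $\FF$, then the affine group
$\FF\rtimes H$ is primitive on $\FF$. Indeed, a block containing $0$ is an
additive subgroup stable under $H$, hence an $\FF$-subspace.

\begin{proposition}\label{prop:inertia}
Let $w$ be a non-empty word.
\begin{parts}
\Part{(a)} The group $I$ preserves each $C_{w^j}$. For $\sigma\in I$ there are
$\theta(\sigma)\in\bfmu_{e_w}$ and $c(\sigma)\in\FF_{q_w}$ such that
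\[
  \bar Z_w(\sigma x)=\theta(\sigma)\bar Z_w(x)+c(\sigma)
  \quad\text{for all $x\in\bigcup_jC_{w^j}$.}
\]
This defines a homomorphism $I\to\FF_{q_w}\rtimes\bfmu_{e_w}$.
\Part{(b)} If $w$ is primitive and $|w|\ge2$, then this homomorphism is
surjective. Hence $I$ acts primitively on $C_w$, and each $I$-orbit in
$C_{w^j}\setminus C_w$ has $e_wq_w$ elements.
\end{parts}
\end{proposition}
\begin{proof}
(a) The local inertia group preserves $v$, fixes the $a_i$, and commutes with
$f$. So it preserves all of the discs $D_u$ and all clusters. Writing
$Z_w=(z-x_0)/\xi$, we have
\[
  Z_w(\sigma x)=\frac{\sigma\xi}{\xi}\,\sigma\bigl(Z_w(x)\bigr)+Z_w(\sigma x_0).
\]
Reduce this identity. Inertia is trivial on the residue field, and
$\sigma x_0\in C_w$, so we get the formula with $c(\sigma)\in\FF_{q_w}$ and with
$\theta(\sigma)$ the reduction of $\sigma\xi/\xi$. Now $\xi$ is a unit times
$(\pi^{1/e_w})^a$ with $a$ prime to $e_w$, and $e_w$ is prime to $p$. Hence
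$\theta$ maps $I$ \emph{onto} $\bfmu_{e_w}$.

(b) The translations in the image form an additive group that is stable under
$\bfmu_{e_w}$. By Lemma~\ref{lem:denominator}(a), this group is $0$ or
$\FF_{q_w}$. Suppose that it is $0$. Then the image is cyclic, generated by an
affine map with non-trivial linear part, so it fixes a point of $\FF_{q_w}$. The
corresponding point of $C_w$ is unramified over $K_\gp$, and so is every point $x$
of its cycle. If $x\in D_i$, then $v(x-a_i)$ is positive, hence at least $1$, and
Lemma~\ref{lem:form}(a) gives $v\bigl(f(x)\bigr)\ge1$. So the whole cycle lies in
one residue class, and $w$ is a power of one letter. This contradiction proves
surjectivity.

Primitivity follows from the observation above. The last assertion holds because
a non-identity affine map over $\FF_{q_w}$ fixes no point outside $\FF_{q_w}$.
\end{proof}

\section{A Bound for the Discrepancy}\label{sec:discrepancy}

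\begin{definition}
Let $n\ge2$ and $B\subseteq X_n$. We put $N_u(B):=\#(B\cap D_u)$, and we define
the \emph{discrepancy} of $B$ to be
\[
  \Ecal(B):=\sum_u\frac{\bigl(N_u(B)-\mu(u)\#B\bigr)^2}{q_u},
\]
where the sum is over all non-empty words.
\end{definition}

\begin{proposition}\label{prop:discrepancy}
There is a constant $c_1$ such that for every $n\ge2$ and every collection
$\Bcal$ of disjoint non-empty subsets of $X_n$ that is permuted by $\Gamma_K$,
\[
  \sum_{B\in\Bcal}\Ecal(B)\le c_1\sum_{B\in\Bcal}\#B\log(2\#B).
\]
\end{proposition}
\begin{proof}
We first compute $g_\gp$. For $x\in X_n$ we have $F(x,1)=F_1(x)\cdot(f(x),1)$,
with $v\bigl(F_1(x)\bigr)=1$ and $f(x)\in D$. So $F^m(x,1)$ is $(f^m(x),1)$ times
a scalar of valuation $1+d+\dots+d^{m-1}$, and $H_\gp(x)=\log|\pi|_\gp/(d-1)$.
Together with~\eqref{eq:res}, this gives
\begin{equation}\label{eq:green}
  g_\gp(x,y)=\Bigl(v(x-y)-\frac1{d-1}\Bigr)\log|\pi|_\gp^{-1}
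  \quad\text{for $x\ne y\in X_n$.}
\end{equation}

Next we expand $\Ecal(B)$. Over the words of length $j$, the $N_u(B)$ add up to
$\#B$, the $\mu(u)$ add up to $1$, and $\mu(u)/q_u=d^{-j}$. Therefore
\[
  \Ecal(B)=\sum_u\frac{N_u(B)^2}{q_u}-\frac{(\#B)^2}{d-1}
  =\sum_{x,y\in B}\Biggl(\,\sum_{u\,:\,x,y\in D_u}\frac1{q_u}-\frac1{d-1}\Biggr).
\]
The inner sum is the supremum of the depths $t_u$ of the discs $D_u$ containing
both $x$ and $y$, or is $0$ if there are none. It is at most $v(x-y)$ if $x\ne y$,
and at most $\tau<1$ if $x=y$. By~\eqref{eq:green},
\[
  \Ecal(B)\le\#B+\frac1{\log|\pi|_\gp^{-1}}\sum_{x\ne y\in B}g_\gp(x,y).
\]
Sum over $B\in\Bcal$. The set of pairs that occur is $\Gamma_K$-stable, so
Theorem~\ref{thm:baker}(b) expresses the contribution of $\gp$ as minus the
contribution of the other places. Theorem~\ref{thm:baker}(a) bounds the latter by
a constant times $\sum\#B\log\#B$.
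\end{proof}

\section{Irreducibility of the Dynatomic Polynomials}\label{sec:irred}

Part (a) of the next result is Theorem~\ref{thm:main}(a). Part (b) is used in
Section~\ref{sec:image}.

\begin{theorem}\label{thm:irred}
For all large $n$, the following are true.
\begin{parts}
\Part{(a)} The group $\Gamma_K$ acts transitively on $X_n$.
\Part{(b)} Every $\Gamma_K$-invariant partition of $X_n$ has either one part or
at least $q^n$ parts.
\end{parts}
\end{theorem}

We need some preparation. Let $\kappa:=q_s/d<1$, so that $\mu(u)\le\kappa^{|u|}$.
A word $i_1\cdots i_j$ has \emph{period} $m\ge1$ if $i_{a+m}=i_a$ whenever
$a+m\le j$. Such a word is determined by its first $m$ letters, so these words
have total measure at most $\kappa^{j-m}$. Hence for $0<l<j$,
\begin{equation}\label{eq:periodic}
  \mu\bigl\{u:|u|=j,\ \text{$u$ has a period at most $j-l$}\bigr\}
  \le\frac{\kappa^l}{1-\kappa}.
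\end{equation}
Let $X_n^\prim$ be the union of the clusters of the primitive words of length
$n$. An imprimitive word of length $n$ has a period at most $n/2$, so
\begin{equation}\label{eq:imprimitive}
  \#(X_n\setminus X_n^\prim)=O(\kappa^{n/2}d^n).
\end{equation}

\begin{definition}
A set $B\subseteq X_n$ is \emph{saturated} if, for each primitive word $w$ of
length $n$, it contains $C_w$ or is disjoint from $C_w$. We put
\[
  k:=\lfloor n/4\rfloor\quad\text{and}\quad B^*:=f^{n-k}(B),
\]
and we fix a number $\eta$ satisfying
\[
  \max\{d/q^2,\ \kappa,\ 1/d\}^{1/4}<\eta<1 .
\]
\end{definition}

\subsection{Saturated Sets Are Very Large or Very Small}

\begin{proposition}\label{prop:dichotomy}
Let $c>0$, and let $n$ be large in terms of $c$. If $B\subseteq X_n$ is saturated
and $\Ecal(B)+\Ecal(B^*)\le cnd^n$, then
\[
  \#B\le\eta^nd^n\quad\text{or}\quad\#B\ge(1-\eta^n)d^n .
\]
\end{proposition}
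\begin{proof}
Let $\alpha:=\#B/d^n$. In this proof $u$ denotes a word of length $n-k$ and $u'$
a word of length $k$.

\emph{Step 1: most discs contain exactly the expected number of points.} Call
$u$ \emph{good} if it has no period at most $n/2$. By~\eqref{eq:periodic}, the
words that are not good have measure at most $\kappa^{n/4}/(1-\kappa)$. If $u$ is
good, then every $uu'$ is primitive. Since $B$ is saturated,
\[
  N_u(B)=q_uq^km_u,\quad\text{where}\quad
  m_u:=\sum_{u'\,:\,C_{uu'}\subseteq B}\frac{q_{u'}}{q^k}\in\ZZ .
\]
On the other hand, $\mu(u)\#B=q_uq^k\cdot\alpha(d/q)^k$. So the term of
$\Ecal(B)$ indexed by $u$ is
\[
  \mu(u)\,d^{n-k}q^{2k}\bigl(m_u-\alpha(d/q)^k\bigr)^2,
\]
and it follows that
\[
  \sum_{u\text{ good}}\mu(u)\bigl(m_u-\alpha(d/q)^k\bigr)^2\le cn(d/q^2)^k .
\]
Let $m$ be an integer nearest to $\alpha(d/q)^k$, and call $u$ \emph{regular} if
it is good and $m_u=m$. If $u$ is good but not regular, then
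$|m_u-\alpha(d/q)^k|\ge1/2$. Hence the words that are not regular have measure at
most
\[
  \delta:=4cn(d/q^2)^k+\frac{\kappa^{n/4}}{1-\kappa}.
\]

\emph{Step 2: reduction modulo $p$.} The integer $q_{u'}/q^k$ equals $1$ for
$u'=1^k$, and is divisible by $p$ for every other $u'$. So for good $u$,
\[
  m_u\equiv
  \begin{cases}
    1\pmod p&\text{if $C_{u1^k}\subseteq B$,}\\
    0\pmod p&\text{if $C_{u1^k}\cap B=\emptyset$.}
  \end{cases}
\]
All regular words have the same $m_u$. Hence there is an $\epsilon\in\{0,1\}$
such that
\[
  \#(B\cap C_{u1^k})=\epsilon\,\#C_{u1^k}\quad\text{for every regular $u$.}
\]

\emph{Step 3: rotation.} The map $f^{n-k}$ sends $C_{u1^k}$ bijectively onto
$C_{1^ku}$, so
\[
  N_{1^k}(B^*)=\sum_u\#(B\cap C_{u1^k}).
\]
Since $\#C_{u1^k}=\mu(u)d^{n-k}q^k$, Steps 1 and 2 give
\[
  \Bigl|\frac{N_{1^k}(B^*)}{d^{n-k}q^k}-\epsilon\Bigr|\le\delta .
\]
We also have $\mu(1^k)\#B^*=\alpha d^{n-k}q^k$. So the single term of
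$\Ecal(B^*)$ indexed by $1^k$ gives
\[
  \Bigl|\frac{N_{1^k}(B^*)}{d^{n-k}q^k}-\alpha\Bigr|
  \le\frac{(q^kcnd^n)^{1/2}}{d^{n-k}q^k}\le(cn)^{1/2}d^{-n/4}.
\]
By the choice of $\eta$, these two estimates imply that
$|\alpha-\epsilon|\le\eta^n$ when $n$ is large.
\end{proof}

\subsection{Small Sets Have Large Discrepancy}

Let $B\subseteq X_n$ be non-empty, and let $j=j(B)$ be the least positive integer
with $d^j\ge\#B$. For $x\in B$, let $u(x)$ be the word of length $j$ such that
$x\in D_{u(x)}$. Given $T\ge2$, we say that $x$ is \emph{$T$-crowded} if
\[
  N_{u(x)}(B)\ge Tq_{u(x)} .
\]

\begin{lemma}\label{lem:crowded}
\leavevmode
\begin{parts}
\Part{(a)} At most $4\Ecal(B)/T$ points of $B$ are $T$-crowded.
\Part{(b)} Let $\Ucal$ be a set of words of length $j$. At most
$Td\,\mu(\Ucal)\#B$ points $x\in B$ have $u(x)\in\Ucal$ and are not $T$-crowded.
\Part{(c)} Suppose that $n$ is large, $B$ is saturated, and $\#B\le\eta^nd^n$.
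Then every point of $B\cap X_n^\prim$ is $n^2$-crowded.
\end{parts}
\end{lemma}
\begin{proof}
(a) For $|u|=j$ we have $\mu(u)\#B\le q_u$. So if $N_u(B)\ge Tq_u$, then the term
of $\Ecal(B)$ indexed by $u$ is at least $N_u(B)^2/(4q_u)\ge TN_u(B)/4$. Now sum
over such $u$.

(b) The number of these points is at most
$\sum_{u\in\Ucal}Tq_u=Td^j\mu(\Ucal)$, and $d^j\le d\,\#B$.

(c) We have $n-j\ge n\log_d(1/\eta)-1$, so $q^{n-j}\ge n^2$. Let $x\in B\cap C_w$
with $w$ primitive of length $n$. Then $C_w\subseteq B\cap D_{u(x)}$ and
$\#C_w\ge q^{n-j}q_{u(x)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:irred}}

\begin{proof}[Proof of \textup{(a)}]
Let $B\subseteq X_n$ be a $\Gamma_K$-orbit. It is saturated by
Proposition~\ref{prop:inertia}(b). The set $B^*$ is also an orbit, so
Proposition~\ref{prop:discrepancy} bounds both $\Ecal(B)$ and $\Ecal(B^*)$ by
$c_1\#B\log(2\#B)$. Thus Proposition~\ref{prop:dichotomy} applies, with a constant
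$c$ that is independent of $n$ and $B$. At most one orbit can have
$(1-\eta^n)d^n$ or more points. So it is enough to derive a contradiction from the
assumption that $\#B\le\eta^nd^n$.

Periodic points have bounded height. By Northcott's theorem, the least size of an
orbit in $X_n$ therefore tends to infinity with $n$, and so does $j=j(B)\le n$.
Put
\[
  T:=j^2,\qquad l:=\lfloor\sqrt j\rfloor,\qquad Q:=j^2d^l .
\]
Let $\Ucal$ be the set of words of length $j$ that either have a period at most
$j-l$, or are a prefix of $www\cdots$ for a primitive $w$ with $e_w\le Q$.
By~\eqref{eq:periodic} and Lemma~\ref{lem:denominator}(b),
\[
  \mu(\Ucal)\le\frac{\kappa^l}{1-\kappa}+Q^2\kappa^j=o(j^{-2}).
\]
Also $\Ecal(B)=O(j\,\#B)$. So the bounds in Lemma~\ref{lem:crowded}(a) and (b)
are both $o(\#B)$. Hence for large $n$, there is a point $x\in B$ that is not
$T$-crowded and has $u:=u(x)\notin\Ucal$.

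By Lemma~\ref{lem:crowded}(c), the point $x$ is not in $X_n^\prim$. Thus
$x\in C_{w^i}$ for a primitive word $w$ and some $i\ge2$, and $x\notin C_w$
because $x$ has exact period $n$. The word $u$ is a prefix of $www\cdots$. Since
$u\notin\Ucal$, we have
\[
  e_w>Q\quad\text{and}\quad|w|>j-l\ge1 .
\]
The second inequality gives $q_u\le d^lq_w$. By
Proposition~\ref{prop:inertia}(b), the $I$-orbit of $x$ has
\[
  e_wq_w>j^2d^lq_w\ge Tq_u
\]
elements. This orbit lies in $B\cap E_w\subseteq B\cap D_u$, so $x$ is
$T$-crowded. This is the required contradiction.
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
Let $\Bcal$ be an invariant partition with $h<q^n$ parts. By (a), the parts all
have the same size. Let $w$ be a primitive word of length $n$. The group $I$ is
primitive on $C_w$ and $\#C_w>h$, so $C_w$ lies in a single part. Thus every part
is saturated.

The sets $B^*$ for $B\in\Bcal$ also form an invariant partition. By
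Proposition~\ref{prop:discrepancy}, there is a constant $c_2$ with
\[
  \sum_{B\in\Bcal}\bigl(\Ecal(B)+\Ecal(B^*)\bigr)\le c_2n\,\#X_n .
\]
Hence at least $2h/3$ parts satisfy $\Ecal(B)+\Ecal(B^*)\le3c_2n\,\#B$.
By~\eqref{eq:count} and~\eqref{eq:imprimitive}, for large $n$ fewer than $h/3$
parts have more than half of their points outside $X_n^\prim$. So some part $B$
satisfies
\[
  \Ecal(B)+\Ecal(B^*)\le3c_2n\,\#B
  \quad\text{and}\quad
  \#(B\cap X_n^\prim)\ge\#B/2 .
\]
If $\#B\le\eta^nd^n$, then Lemma~\ref{lem:crowded}(a) and (c) give
$\#B/2\le12c_2\#B/n$, which is false for large $n$. So
Proposition~\ref{prop:dichotomy} shows that $\#B\ge(1-\eta^n)d^n>\#X_n/2$.
Therefore $h=1$.
\end{proof}

\section{The Image of $\rho_n$}\label{sec:image}

In this section we prove Theorem~\ref{thm:main}(b). Throughout, $n$ is large,
$r=r_n$, and $\Omega$ is the set of the $r$ cycles of length $n$. We begin by
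finding a subgroup of $G_n$ with small support.

\begin{lemma}\label{lem:jordan}
There are a subgroup $J\subseteq G_n$ and a set $\Delta\subset\Omega$ with
$\#\Delta=q^{n-1}q_2$ such that $J$ acts primitively on $\Delta$ and fixes every
element of $\Omega\setminus\Delta$.
\end{lemma}
\begin{proof}
Let $w=1^{n-1}2$, and write $q_w=p^N$, so that $N=(n-1)b_1+b_2$. Let $\Delta$ be
the set of cycles that meet $C_w$. By Proposition~\ref{prop:clusters}(c), the
$I$-sets $\Delta$ and $C_w$ are isomorphic.

Theorem~\ref{thm:classical}(a) gives a prime $\ell$ modulo which $p$ has order
$N$. We have $\ell>N>q_2$, so $\ell$ divides $e_w$ by
Lemma~\ref{lem:denominator}(c). Let $J$ be the subgroup of $\rho_n(I)$ generated
by its elements of $\ell$-power order. By Proposition~\ref{prop:inertia}(b), the
group $\rho_n(I)$ acts on $C_w$ as $\FF_{q_w}\rtimes\bfmu_{e_w}$. Elements of
order $\ell$ in this quotient lift to elements of $\ell$-power order. So the image
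of $J$ contains $\FF_{q_w}\rtimes\bfmu_\ell$, which is primitive because
$\FF_p(\bfmu_\ell)=\FF_{p^N}$.

Now let $w'=i_1\cdots i_n$ be any word of length $n$, and write $q_{w'}=p^{N'}$.
By Proposition~\ref{prop:inertia}(a), the group $I$ acts on $C_{w'}$ through a
group of order dividing $p^{N'}(p^{N'}-1)$. So $J$ acts trivially on
$C_{w'}\cap X_n$ unless $N$ divides $N'$. By~\eqref{eq:sizes} we have
$N'\le nb_s<2N$, so in that case $N'=N$, that is,
\[
  \sum_{a=1}^n(b_{i_a}-b_1)=b_2-b_1 .
\]
This forces $w'$ to be a rotation of $w$. Hence $J$ fixes every cycle outside
$\Delta$.
\end{proof}

\begin{proposition}\label{prop:alternating}
The image of $G_n$ in $\Scal_r$ contains $\Acal_r$.
\end{proposition}
\begin{proof}
The image is transitive by Theorem~\ref{thm:irred}(a). Consider a system of blocks
in $\Omega$ of size greater than $1$. We claim that $\Delta$ lies in one block. If
not, then the primitivity of $J$ shows that each block meets $\Delta$ at most
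once. A block that meets $\Delta$ then also contains a cycle fixed by $J$. So it is
$J$-stable and contains $\Delta$, which is a contradiction.

The number of blocks is therefore at most $r/\#\Delta\le(d/q)^n<q^n$. The blocks
give an invariant partition of $X_n$, so there is only one of them by
Theorem~\ref{thm:irred}(b). Thus the image is primitive. Since $d>q$, we have
$1<\#\Delta<r/2$ for large $n$, and Theorem~\ref{thm:classical}(b) completes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}(b)}]
Let $M:=G_n\cap(\ZZ/n\ZZ)^r$. By Proposition~\ref{prop:alternating}, the group $M$
is stable under $\Acal_r$.

We claim that some $(m_1,\dots,m_r)\in M$ has $m_1-m_2=1$. Suppose not. The
differences $m_1-m_2$ form a subgroup of $\ZZ/n\ZZ$, so they are all divisible by
some prime $\ell\mid n$. By the $2$-transitivity of $\Acal_r$, every vector in $M$
is constant modulo $\ell$.

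Let $Y$ be the quotient of $X_n$ by $f^\ell$. The map $f$ induces on $Y$ a group
$\Lambda$ of order $\ell$. This group commutes with $G_n$ and acts simply
transitively on each fiber of $Y\to\Omega$, and $M$ acts on $Y$ through $\Lambda$.
Let $\Sigma$ be the group of permutations of $Y$ generated by $\Lambda$ and by the
inverse image of $\Acal_r$ in $G_n$. Then $\Sigma$ is a central extension of
$\Acal_r$ by $\Lambda$, and the stabilizer $\Sigma_y$ of a point $y\in Y$ maps
isomorphically onto a copy of $\Acal_{r-1}$. Theorem~\ref{thm:classical}(c) shows
that
\[
  \Sigma=\Lambda\times\Sigma'\quad\text{with}\quad
  \Sigma'=[\Sigma,\Sigma]\cong\Acal_r .
\]
Each $\Sigma_y$ is perfect, so it lies in $\Sigma'$. Hence $\Sigma'$ has $\ell$
orbits on $Y$, each of size $r$. The group $G_n$ normalizes $\Sigma'$, so these
orbits give an invariant partition of $X_n$ into $\ell$ parts. Since
$1<\ell<q^n$, this contradicts Theorem~\ref{thm:irred}(b), and the claim is proved.

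Take a vector $\boldsymbol m\in M$ as in the claim. Since $r-2>n$, there are
distinct indices $i,j\ge3$ with $m_i=m_j$. Then $M$ contains
\[
  \boldsymbol m-(1\,2)(i\,j)\,\boldsymbol m=\bfe_1-\bfe_2,
\]
and hence $M\supseteq V_n$. Finally, $G_n/V_n$ is a subgroup of
$W_n/V_n\cong\ZZ/n\ZZ\times\Scal_r$ whose projection to $\Scal_r$ contains
$\Acal_r$. Its commutator subgroup is thus $0\times\Acal_r$. So $G_n$ contains
$V_n\rtimes\Acal_r=W_n'$.
\end{proof}

\section{The Image of $\rho$ and Two Applications}\label{sec:adelic}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}(c)}]
For large $m$, part (b) shows that $\Acal_{r_m}$ is the only non-abelian
composition factor of $G_m$. By~\eqref{eq:count}, the sequence $r_m$ is eventually
strictly increasing. So if $n$ is large, then $\Acal_{r_n}$ is not a composition
factor of any $G_m$ with $m\ne n$.

Let $L_n$ be the compositum of the fields $K(X_m)$ with $m\ne n$, and let
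$R:=\rho_n\bigl(\Gal(\Kbar/L_n)\bigr)$. Then $G_n/R$ is the Galois group of
$K(X_n)\cap L_n$ over $K$. It is a quotient of a subdirect product of finitely many
$G_m$ with $m\ne n$, so $\Acal_{r_n}$ is not one of its composition factors. The
image of $W_n'$ in $G_n/R$ is a normal subgroup, and is therefore trivial by
Lemma~\ref{lem:wreath}(a). Hence $W_n'\subseteq R$. In other words, the image of
$\rho$ contains the factor $W_n'$ of the product. The image is closed, so after
enlarging $n_0$ we see that it contains $\prod_{n\ge n_0}W_n'$.

The group $\rho\bigl(\Gal(\Kbar/K^{\ab})\bigr)$ is the closure of the commutator
subgroup of the image of $\rho$. So it is contained in $\prod_{n\ge1}W_n'$, and it
contains the perfect groups $W_n'$ for $n\ge n_0$.
\end{proof}

For the first application, we recall from~\cite[Section~10]{DS} that the geometric
points of $\Mcal_d^1[\Pcal]$ are the conjugacy classes of maps of degree $d$
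equipped with distinct marked points on which the map acts as the portrait $\Pcal$
prescribes.

\begin{corollary}\label{cor:portraits}
Let $f\in K(z)$ be wild. Let $\Pcal$ be an unweighted portrait that is a disjoint
union of cycles of length at least $n_0$, with at most $r_n-2$ cycles of length
$n$ for each $n$. Then the fiber of
\[
  \Mcal_d^1[\Pcal]\longrightarrow\Mcal_d^1
\]
over the class of $f$ is irreducible over $K$, and even over $K^{\ab}$.
\end{corollary}
\begin{proof}
Every geometric point of the fiber is represented by $f$ together with a marking.
Suppose that $\Pcal$ has $m_n$ cycles of length $n$. Then a marking amounts to a
choice, for each $n$, of an $m_n$-tuple of points of $X_n$ in distinct cycles. By
Theorem~\ref{thm:main}(c) and Lemma~\ref{lem:wreath}(b), the group
$\Gal(\Kbar/K^{\ab})$ is transitive on these choices.
\end{proof}

The uniform boundedness conjecture of Morton and Silverman, which is discussed
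in~\cite[Section~17]{DS}, predicts a bound for the number of periodic points in a
number field in terms of $d$ and the degree of the field. For a fixed wild map, we
can determine the exact dependence on the degree.

\begin{corollary}\label{cor:count}
Let $f\in K(z)$ be wild, and let $\epsilon>0$. There is a constant
$C=C(f,K,\epsilon)$ such that for every finite extension $L/K$,
\[
  \#\bigl\{x\in\PP^1(L):\text{$x$ is periodic for $f$}\bigr\}
  \le(1+\epsilon)\log_d[L:K]+C .
\]
The factor $1+\epsilon$ cannot be replaced by any number less than $1$.
\end{corollary}
\begin{proof}
Fix a large $n_1\ge n_0$. For $n\ge n_1$, let $m_n$ be the number of $n$-cycles in
$\PP^1(L)$, and let $m_n':=\min\{m_n,r_n-2\}$, so that $m_n'\ge(1-2/r_n)m_n$.
Choose one point from each of $m_n'$ of these cycles. By
Theorem~\ref{thm:main}(c) and Lemma~\ref{lem:wreath}(b), the Galois orbit of the
tuple of all chosen points has size
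\[
  \prod_{n\ge n_1}n^{m_n'}\frac{r_n!}{(r_n-m_n')!}
  \ge\prod_{n\ge n_1}\Bigl(\frac{nr_n}3\Bigr)^{m_n'}
  \ge\prod_{n\ge n_1}d^{(n-1)m_n'} .
\]
Here we have used $r!/(r-m)!\ge(r!)^{m/r}\ge(r/3)^m$, then~\eqref{eq:count} and
$d\ge12$. The size of the orbit is at most $[L:K]$. So if $n_1$ is large in terms
of $\epsilon$, then
\[
  \sum_{n\ge n_1}nm_n\le(1+\epsilon)\sum_{n\ge n_1}(n-1)m_n'
  \le(1+\epsilon)\log_d[L:K].
\]
The points of period less than $n_1$ contribute at most a constant.

For the last assertion, let $x\in X_n$ with $n\ge2$. The field $K(x)$ has degree at
most $d^n$ over $K$ and contains $n$ periodic points.
\end{proof}

\section{Further Questions}\label{sec:questions}

Theorem~\ref{thm:main} reduces the surjectivity of $\rho_n$, for a wild map and
large $n$, to the surjectivity of one character with values in
$W_n/W_n'\cong\ZZ/n\ZZ\times\ZZ/2\ZZ$. For elliptic curves the corresponding
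character is the determinant, and the Weil pairing identifies it. We know of no
substitute for the Weil pairing here.

\begin{question}
Is there a wild map for which $\rho_n$ is surjective for all large $n$?
\end{question}

The proof of Proposition~\ref{prop:dichotomy} depends on the arithmetic of $d$ in
two places. Step~1 needs the local degrees $q_i$ to have a common factor larger
than $\sqrt d$, and Step~2 needs the smallest of them to occur only once. The first
condition cannot be met when $d$ is prime, so the following question seems to
require a different idea.

\begin{question}
Is there a $c\in\QQ$ such that the $n$th dynatomic polynomial of $z^2+c$ is
irreducible over $\QQ$ for all large $n$?
\end{question}

\end{document}
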